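\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}

\title{Orbiting charges and non-ergodic geodesic flows on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geodesic flow, K3 surfaces, Ricci-flat K\"ahler metrics, KAM theory, quantum ergodicity}

\begin{document}

\begin{abstract}
We find an open set of Ricci-flat metrics on the K3 surface whose geodesic flow is not ergodic: invariant tori fill a set of positive measure. For almost every metric in an open subset, the Laplacian is not quantum ergodic either. We also obtain non-ergodic, simply connected examples with holonomy $SU(n)$ and $Sp(n)$ for every $n\geq 2$.

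The tori come from electrostatics. On Foscolo's collapsing K3 surfaces, nearly vertical geodesics move like a test charge. An Atiyah--Hitchin bubble attracts this charge, and the tide raised by the other bubbles makes its orbits nondegenerate in the sense of KAM theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

Among the first things one asks about a geodesic flow is whether it is ergodic. On a closed manifold of negative curvature it is, and on a flat torus it is not. Compact simply connected Ricci-flat manifolds fit neither model. Their sectional curvature takes both signs, they have no Killing fields to supply conserved quantities, and their metrics come from an existence theorem.

There are good reasons to regard these flows as chaotic. The K3 surface is rationally hyperbolic, so every smooth metric on it has positive topological entropy \cite{Pat}. In Physics, the flow is the classical limit of the point-particle sector of a sigma model. Afkhami-Jeddi, Ashmore and C\'ordova \cite{AAC} computed Laplace spectra of K3 surfaces and quintic threefolds numerically and found random matrix statistics, the usual signature of chaotic classical motion \cite{BGS}. This leads to two questions.
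\begin{itemize}
\item Is the geodesic flow of an irreducible, simply connected, compact Ricci-flat manifold always ergodic?
\item Do almost all of its Laplace eigenfunctions equidistribute?
\end{itemize}
To our knowledge, neither property has been proved or disproved for any such manifold. The work on their geodesics that we know of concerns closed geodesics \cite{GD,Lye,Oli}, and these form a set of measure zero. In this article we answer both questions in the negative.

\subsection{Summary}

Foscolo \cite{Fos} constructed Ricci-flat metrics on the K3 surface which collapse along circles to the quotient of a flat $3$-torus by $\Z_2$. Away from finitely many points they are modelled on a Gibbons--Hawking metric, which is determined by the electric potential $h$ of a configuration of point charges. Our starting point is an idea of Oliveira \cite{Oli}: the circles over the electrostatic equilibria of $h$ are geodesics of the model, and the nondegenerate ones survive in the true metric.

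Since $h$ is harmonic, these equilibria are unstable and trap nothing. We therefore let the charge move. Geodesics which are almost tangent to the circles are governed by Newton's equation
\begin{equation}\label{eq:Newton}
\ddot x=-\tfrac12\nabla h(x),
\end{equation}
and we show that nondegenerate invariant tori of \eqref{eq:Newton} also survive in the true metric. Some of Foscolo's charges are negative, and near these \eqref{eq:Newton} is a perturbed Kepler problem. This is where we find the tori.

The Kepler orbits themselves are well known. Gibbons and Manton \cite{GM} found them in the asymptotic model of the Atiyah--Hitchin manifold, and Wojtkowski \cite{Woj} used KAM theory to obtain bounded geodesics of the Atiyah--Hitchin metric. However, the $SO(3)$-symmetry of that metric makes its invariant tori degenerate, so the KAM theorem does not carry them over to a compact manifold. In our setting the degeneracy is removed by the field of the remaining charges.

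\subsection{Main result}

We first describe the data, leaving the details to Section \ref{sec:Foscolo}. Let $q_1,\dots,q_8$ be the fixed points of $x\mapsto -x$ on a flat torus $\T_\Lambda=\R^3/\Lambda$, with $q_1=0$, and let $\pm p_1,\dots,\pm p_n$ be further distinct points. Choose integers $m_j\geq0$ and $k_i\geq1$ with $\sum m_j+\sum k_i=16$. The function $h$ is the potential of charges $2m_j-4$ at $q_j$ and $k_i$ at $\pm p_i$. Foscolo's K3 surface $X_\epsilon$ is assembled from the following pieces.
\begin{enumerate}
\item A region $K_\epsilon$, fibred by circles of length close to $2\pi\epsilon$ over most of $\T_\Lambda/\Z_2$.
\item A small ALF gravitational instanton of type $D_{m_j}$ at each $q_j$. For $m_j=0$ this is the Atiyah--Hitchin manifold.
\item A small ALF gravitational instanton of type $A_{k_i-1}$ at each pair $\pm p_i$.
\end{enumerate}
As $h$ is even, near the origin we have
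\begin{equation}\label{eq:tide}
\tfrac12h(x)=-\frac{2-m_1}{2|x|}+\mathrm{const}+Q(x)+O(|x|^4),
\end{equation}
where $Q$ is a harmonic quadratic form. We call $Q$ the \emph{tide} at $q_1$. Set
$$Q_0=3x_3^2-|x|^2,\qquad U_R=\{R/2<|x|<2R,\ |x_3|<|x|/2\}.$$

\begin{theorem}\label{thm:main}
There is an open cone $\cC$ of harmonic quadratic forms, containing $\pm Q_0$, with the following property. Suppose that $m_1\leq1$ and $Q\in\cC$. If $R>0$ is small enough, and $\epsilon$ is small enough depending on $R$, then:
\begin{itemize}
\item the unit cotangent bundle of $X_\epsilon$ contains a set of positive Liouville measure which is a union of invariant $4$-tori, and the geodesics on these tori stay over the ring $U_R$ for all time;
\item the same is true for every metric which is sufficiently close to that of $X_\epsilon$ in $C^\infty$.
\end{itemize}
In particular, the moduli space of Ricci-flat metrics on the K3 surface contains a non-empty open set on which the geodesic flow is not ergodic.
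\end{theorem}

The hypotheses are met in the following example.

\begin{example}\label{ex:main}
Take $\Lambda=\Z^3$, all $m_j=0$, $k_1=k_2=8$, and $p_1=(0,0,a)$, $p_2=(\frac12,0,a)$. Near the origin,
$$h=-\frac2{|x|}+\frac4{|x-p_1|}+\frac4{|x+p_1|}+h_1,$$
where $h_1$ is harmonic on a fixed ball, with derivatives bounded uniformly as $a\to0$. Hence $Q=2a^{-3}Q_0+O(1)$, which lies in $\cC$ for small $a>0$.
\end{example}

Let us comment on the proof. The motion has three time scales. A geodesic winds very quickly around the collapsing circle, its projection travels along a Kepler ellipse, and the tide makes this ellipse precess slowly. The slowest motion is described by the Hamiltonian of Lidov and Kozai \cite{Lid,Koz}, for which the twist condition is a $2\times2$ determinant. We then restore the two faster angles one at a time. Problems of this kind go back to Arnold \cite{Arn}. Here each fast angle is unwrapped on a finite cover, where the usual KAM theorem applies with constants independent of the time scales.

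\subsection{Other results}

An orthonormal basis $(\psi_j)$ of Laplace eigenfunctions is \emph{quantum ergodic} if
$$\frac1N\sum_{j\leq N}\big|\langle B\psi_j,\psi_j\rangle-\overline{\sigma_B}\big|\longrightarrow0$$
for every classical pseudodifferential operator $B$ of order zero. Here $\overline{\sigma_B}$ is the Liouville mean of the principal symbol. This property follows from ergodicity of the geodesic flow, but its failure is not a formal consequence of Theorem \ref{thm:main}.

\begin{theorem}[Failure of quantum ergodicity]\label{thm:quantum}
There is a non-empty open subset of the moduli space of Ricci-flat metrics on the K3 surface such that, for Lebesgue almost every metric in it, no orthonormal eigenbasis is quantum ergodic.
\end{theorem}

The strategy of comparing the speeds of eigenvalues and of quasimodes along a family is due to Hassell \cite{Has}. Gomes \cite{Gom} applied it to families of KAM Hamiltonians which start from an integrable one. Our families must stay Ricci-flat, and we use a variant which needs quasimodes only for one metric at a time.

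Our last result extends Theorem \ref{thm:main} to higher dimensions.

\begin{theorem}[Calabi--Yau and hyperK\"ahler examples]\label{thm:higher}
For every $n\geq2$ there are compact simply connected Ricci-flat manifolds with holonomy $SU(n)$, and with holonomy $Sp(n)$, whose geodesic flow is not ergodic. The same holds for all nearby metrics on these manifolds.
\end{theorem}

All our examples are close to a degeneration. We make no claim about the rest of the moduli space, or about the motion in the complement of the tori.

\subsection{Organization}

Section \ref{sec:prelim} collects the tools from KAM theory, and Section \ref{sec:Foscolo} recalls Foscolo's metrics. In Section \ref{sec:charge} we construct tori for the test charge. In Section \ref{sec:geodesics} we transfer them to $X_\epsilon$ and prove Theorem \ref{thm:main}. Theorem \ref{thm:quantum} is proved in Section \ref{sec:quantum}, and Section \ref{sec:examples} contains the examples of Theorem \ref{thm:higher}.

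\section{Preliminaries}\label{sec:prelim}

In \ref{ss:KAM} we state the KAM theorem and introduce the tori that we shall work with. In \ref{ss:fast} we show that they survive the addition of a fast angle, and in \ref{ss:quasi} we recall the quasimodes that they carry.

\subsection{KAM families and twist tori}\label{ss:KAM}

Let $\T^d=\R^d/2\pi\Z^d$, let $B_\rho\subset\R^d$ be the ball of radius $\rho$, and give $\T^d\times\R^d$ the symplectic form $\sum dI_i\wedge d\varphi_i$. A vector $\omega$ is \emph{Diophantine} if $|\langle k,\omega\rangle|\geq\gamma|k|^{-\nu}$ for some $\gamma,\nu>0$ and all $k\in\Z^d\setminus\{0\}$.

Let $H$ be a smooth function on a symplectic $2d$-manifold $N$. A \emph{KAM family} for $H$ consists of a ball $B$, a symplectic embedding $\chi:\T^d\times B\to N$, a function $H_*\in C^\infty(B)$ with invertible Hessian, and a compact set $\cS\subset B$ of positive measure, such that:
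\begin{itemize}
\item $H\circ\chi-H_*$ vanishes to infinite order along $\T^d\times\cS$;
\item the vectors $\nabla H_*(I)$, $I\in\cS$, are Diophantine with common constants.
\end{itemize}
The tori $\chi(\T^d\times\{I\})$, $I\in\cS$, are then invariant and fill a set of positive measure. We use the KAM theorem in the form proved by P\"oschel \cite[Theorems A and B]{Pos}.

\begin{theorem}[P\"oschel]\label{thm:KAM}
There is an integer $r=r(d)$, and for each invertible symmetric $d\times d$ matrix $A$ a number $\eta>0$, such that the following holds. For every $\varpi\in\R^d$ and every smooth $f$ with $\|f\|_{C^r}<\eta$, the Hamiltonian
$$\langle\varpi,I\rangle+\tfrac12\langle AI,I\rangle+f(\varphi,I)$$
has a KAM family in $\T^d\times B_1$.
\end{theorem}

It is essential for us that $\eta$ does not depend on $\varpi$. Indeed, changing $\varpi$ amounts to translating the domain of the fixed Hamiltonian $\frac12\langle AI,I\rangle$, and P\"oschel's threshold is independent of the domain. Moreover, for $\nu>d-1$ the vectors violating the Diophantine inequality occupy measure $O(\gamma)$ in a ball of fixed radius, wherever it is centred.

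Now let $\cT$ be an embedded invariant Lagrangian torus on which the flow is smoothly conjugate to a linear flow with Diophantine frequency $\omega$. In Weinstein coordinates extending the linearizing angles,
\begin{equation}\label{eq:normal}
H=c+\langle\omega,I\rangle+\tfrac12\langle AI,I\rangle+O(|I|^3),
\end{equation}
where at first $A=A(\varphi)$. Changing the Weinstein coordinates alters $A(\varphi)$ by a term $\langle\omega,\partial_\varphi\rangle S(\varphi)$, with $S$ an arbitrary symmetric matrix function. So the mean of $A$ is an invariant, and since $\omega$ is Diophantine we can make $A$ constant. We call $\cT$ a \emph{twist torus} if this matrix is invertible.

Every torus of a KAM family is a twist torus. Neither notion is affected if we multiply $H$ or the symplectic form by a non-zero constant.

\begin{lemma}\label{lem:open}
\leavevmode
\begin{itemize}
\item[(a)] Suppose that $H_0$ has the form \eqref{eq:normal} in a symplectic chart, with $A$ constant and invertible and with $\omega$ arbitrary. Let $\mathcal U$ be a neighbourhood of $\{I=0\}$. Then every $H$ which is sufficiently $C^r$-close to $H_0$ on $\mathcal U$ has a KAM family in $\mathcal U$.
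\item[(b)] Let $\pi:\tilde N\to N$ be a finite normal covering of symplectic manifolds. The image of a twist torus of $H\circ\pi$ is a twist torus of $H$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), substitute $I=\rho I'$. Then
$$\rho^{-2}(H_0-c)=\langle\rho^{-1}\omega,I'\rangle+\tfrac12\langle AI',I'\rangle+O(\rho)$$
in $C^r(\T^d\times B_1)$. Fix $\rho$ so that the last term is smaller than $\eta/2$ and the chart lies in $\mathcal U$. Theorem \ref{thm:KAM} then applies to every nearby $H$.

For (b), let $\tilde\cT$ be the twist torus. Its images under deck transformations are minimal sets of the flow, so each either equals $\tilde\cT$ or is disjoint from it. The stabilizer of $\tilde\cT$ commutes with a minimal linear flow, and therefore acts by translations. Hence $\pi(\tilde\cT)$ is an embedded Lagrangian torus with a linear flow. Its frequency is the image of the original one under a non-singular integer matrix, so it is Diophantine. Weinstein coordinates for $\pi(\tilde\cT)$ lift to Weinstein coordinates for $\tilde\cT$, up to a linear change. The two mean matrices are thus congruent.
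\end{proof}

\subsection{Adding a fast angle}\label{ss:fast}

\begin{lemma}\label{lem:fast}
Let $H_0$ have a twist torus $\cT$ in a symplectic $2d$-manifold, let $\mathcal U$ be a neighbourhood of $\cT$, and let $\kappa\neq0$. On $\mathcal U\times(\R/\ell_i\Z)\times(-1,1)$, with the form $dY\wedge d\vartheta$ on the last two factors, consider
$$H_i=\varpi_iY+\tfrac12\kappa Y^2+H_0+f_i .$$
Assume that $\varpi_i\in\R$ is arbitrary, that $\ell_i\to0$, and that $f_i\to0$ in $C^{r(d+1)}$, with derivatives along the circle taken with respect to $\vartheta$. Then $H_i$ has a twist torus for all large $i$.
\end{lemma}

\begin{proof}
Choose integers $N_i$ such that $c_i=N_i\ell_i/2\pi\to1$, and pass to the $N_i$-fold cover of the circle. There we use the symplectic coordinates $\varphi_0=\vartheta/c_i\in\R/2\pi\Z$ and $I_0=c_iY$. Take also coordinates near $\cT$ in which $H_0$ has the form \eqref{eq:normal} with $A$ constant.

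Substitute $(I_0,I)=\rho(I_0',I')$ and divide by $\rho^2$. Up to a constant, $H_i$ becomes the sum of a linear function of the actions, the quadratic form with matrix $\kappa\oplus A$, and a remainder. The remainder is $O(\rho)+\rho^{-2}o(1)$ in $C^{r(d+1)}$ as $i\to\infty$. Fixing first $\rho$ and then taking $i$ large, Theorem \ref{thm:KAM} gives a twist torus on the cover. It descends by Lemma \ref{lem:open}(b).
\end{proof}

\subsection{Quasimodes}\label{ss:quasi}

The \emph{geodesic Hamiltonian} of a metric $g$ is $\frac12|\xi|_g^2$. The next result is due to Lazutkin and, in any dimension, to Colin de Verdi\`ere \cite{CdV,Laz}; see also \cite{Pop}. It is only used in Section \ref{sec:quantum}.

\begin{theorem}[Colin de Verdi\`ere, Lazutkin]\label{thm:quasi}
Let $(X,g)$ be a closed $d$-manifold whose geodesic Hamiltonian has a KAM family in $T^*X\setminus0$. There is $c>0$ such that, for every large $E$, there are at least $cE^{d/2}$ smooth functions $v_m$ and numbers $\mu_m\in[cE,E/c]$ with
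$$\|(\Delta-\mu_m)v_m\|_{L^2}=O(E^{-\infty}),\qquad \langle v_m,v_{m'}\rangle=\delta_{mm'}+O(E^{-\infty}).$$
With semiclassical parameter $E^{-1/2}$, these functions are microlocalized on the union of the tori. All estimates are uniform in $m$ and $m'$.
\end{theorem}

\section{Foscolo's $K3$ surfaces}\label{sec:Foscolo}

In this section we record what we need from \cite{Fos}, in the notation of \cite{Oli}. We then note a symmetry of Example \ref{ex:main}, which is only needed in Section \ref{sec:examples}.

\subsection{The collapsing region}

Let $\tau(x)=-x$ and let $T=\T_\Lambda\setminus\{q_j,\pm p_i\}$. The function $h$ is harmonic on $T$, and at a charge $k$ its singular part is $k/2$ times the inverse distance. There is a circle bundle $P\to T$ with a connection form $\theta$ such that $d\theta=-*dh$. Any such connection may be used. The involution $\tau$ lifts to a free involution of $P$ which reverses $\theta$. With $h_\epsilon=1+\epsilon h$, the Gibbons--Hawking ansatz gives
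\begin{equation}\label{eq:GH}
g^{gh}_\epsilon=\epsilon^2h_\epsilon^{-1}\theta^2+h_\epsilon|dx|^2,\qquad
\omega^{gh}_1=\epsilon\,\theta\wedge dx_1+h_\epsilon\,dx_2\wedge dx_3,
\end{equation}
together with $\omega_2^{gh}$ and $\omega_3^{gh}$, obtained by cyclic permutation. These descend to $P/\Z_2$.

Foscolo removes the part of $P/\Z_2$ within distance about $\epsilon^{2/5}$ of the charges and glues in the ALF spaces, with lengths scaled by $\epsilon$. A contraction argument then corrects the glued triple to a hyperK\"ahler triple $\omega_i^{hk}$, with metric $g_\epsilon^{hk}$, on the K3 surface $X$. We write $X_\epsilon=(X,g_\epsilon^{hk})$. We need two properties, which come from \cite[Theorem 6.15 and its proof]{Fos}; see also \cite[Section 3]{Oli}.
\begin{enumerate}
\item[(F1)] Over each compact subset of $T$, the tensors $g^{hk}_\epsilon-g^{gh}_\epsilon$ and $\omega_i^{hk}-\omega_i^{gh}$ are $O(\epsilon^2)$, together with each of their $g_\epsilon^{gh}$-covariant derivatives.
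\item[(F2)] The metric $g_\epsilon^{hk}$ is uniformly equivalent to the glued metric. Thus $X_\epsilon$ has volume $O(\epsilon)$. For fixed small $\rho$ and all small $\epsilon$, the part over the $\rho$-balls about the charges, ALF pieces included, has volume at most $C\rho^3\epsilon$.
\end{enumerate}
Foscolo's exponent in (F1) is larger than $2$, and for us $o(\epsilon)$ would suffice.

\subsection{An involution}

In Example \ref{ex:main}, the charges are invariant under the rotation
$$\sigma(x)=(\tfrac12-x_1,-x_2,x_3),$$
which commutes with $\tau$ on $\T_\Lambda$.

\begin{lemma}\label{lem:involution}
In Example \ref{ex:main}, one can arrange that $\sigma$ lifts to an isometric involution of $X_\epsilon$ which acts on the triple by $\mathrm{diag}(-1,-1,1)$. Its fixed set is non-empty and lies over the circles $\{x_1=\pm\frac14,\ 2x_2\in\Z\}$.
\end{lemma}

\begin{proof}
Let $G=\langle\sigma,\tau\rangle\cong\Z_2^2$, and label the $q_j$ so that $q_1,\dots,q_4$ represent the four $\sigma$-orbits. Choose an integral $1$-chain $c_0$ made of arcs missing the above circles, with $\partial c_0=8p_1-2(q_1+\dots+q_4)$. Then $c=\sum_{\gamma\in G}\gamma_*c_0$ is $G$-invariant, and its boundary is the configuration of charges.

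Let $\delta_c$ be the current of $c$, signed so that $-*dh-2\pi\delta_c$ is closed. This current pairs to zero with each $dx_i$, because $\int\partial_ih=0$ and, by $\tau$-invariance, $\int_cdx_i=0$. It therefore has a unique coexact primitive $\cA$, which is smooth away from $c$. Uniqueness gives $\sigma^*\cA=\cA$ and $\tau^*\cA=-\cA$.

The connection $\theta=d\psi+\cA$, $\psi\in\R/2\pi\Z$, has smooth curvature and trivial limiting holonomy around $c$. So it extends across $c\cap T$ and defines $P$. The maps $(x,\psi)\mapsto(\sigma x,\psi)$ and $(x,\psi)\mapsto(\tau x,-\psi)$ extend to commuting involutions of $P$. The first preserves $g_\epsilon^{gh}$ and acts on the triple as stated.

In $\T_\Lambda/\Z_2$, the map $\sigma$ permutes the charges without fixing any of them. Use the same ALF space, with transported gluing data, at the two points of each pair. The glued triple is then equivariant. Foscolo's correction is the unique small solution of an equation which is natural under diffeomorphisms and constant rotations of the triple, so it is equivariant too. Finally, $\sigma\tau$ has no fixed points on $\T_\Lambda$, while the lift of $\sigma$ fixes the fibres over the stated circles.
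\end{proof}

\section{The test charge}\label{sec:charge}

Equation \eqref{eq:Newton} is generated by the Hamiltonian
$$H^{tc}(x,y)=\tfrac12|y|^2+\tfrac12h(x)$$
on $T\times\R^3$. In this section we construct twist tori of $H^{tc}$ near an attracting charge. We first treat the precession of the Kepler ellipses, and then add the motion along them.

\subsection{The averaged tide}

Consider the Kepler Hamiltonian $\frac12|y|^2-1/|x|$. For an ellipse of semi-major axis $a$, eccentricity $e$ and inclination $\iota$, the Delaunay actions are
$$L=\sqrt a,\qquad G=L\sqrt{1-e^2},\qquad\Theta=G\cos\iota .$$
Their conjugate angles are the mean anomaly $l$, the argument of the pericentre $w$, and the longitude of the node $\Omega$. These are smooth symplectic coordinates on $\{0<\Theta<G<L\}$, and the Kepler Hamiltonian equals $-1/(2L^2)$; see \cite{AKN}.

For a quadratic form $Q$, let $F_Q$ be the mean of $Q(x)$ over $l$, evaluated at $L=1$. It is a Hamiltonian with two degrees of freedom $(G,w)$ and $(\Theta,\Omega)$, and it depends linearly on $Q$.

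\begin{proposition}\label{prop:secular}
There is an open cone $\cC$ containing $\pm Q_0$ such that, for $Q\in\cC$, the Hamiltonian $F_Q$ has a twist torus on which $0<e,\iota<1/10$.
\end{proposition}

\begin{proof}
Let $z_1,z_2$ be Cartesian coordinates in the plane of the ellipse, with $z_1$ pointing to the pericentre. For $a=1$, the means of $z_1^2$, $z_2^2$ and $z_1z_2$ over $l$ are $\frac12(1+4e^2)$, $\frac12(1-e^2)$ and $0$. As $x_3=\sin\iota\,(z_1\sin w+z_2\cos w)$, we obtain the Lidov--Kozai Hamiltonian
\begin{align*}
-4F_{Q_0}&=(2+3e^2)(3\cos^2\iota-1)+15e^2\sin^2\iota\,\cos2w\\
&=15\frac{\Theta^2}{G^2}-5-9\Theta^2+3G^2+15(1-G^2)\Big(1-\frac{\Theta^2}{G^2}\Big)\cos2w .
\end{align*}
Put $J_1=G-1$ and $J_2=\Theta-1$, so that $J_2<J_1<0$. Expanding at $J=0$,
$$-4F_{Q_0}=4-24J_1+12J_2+\tfrac12\langle AJ,J\rangle+60J_1(J_2-J_1)\cos2w+O(|J|^3),$$
where
$$A=\begin{pmatrix}96&-60\\-60&12\end{pmatrix},\qquad\det A=-2448\neq0 .$$

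Substitute $J=\rho\,((-2,-6)+I)$ with $|I|<3/2$, which stays in the region $J_2<J_1<0$, and divide by $\rho^2$. Up to a constant we get
$$\rho^{-1}(-24I_1+12I_2)+\langle\varpi_0,I\rangle+\tfrac12\langle AI,I\rangle+b(I)\cos2w+O(\rho).$$
Here the vector $\varpi_0$ and the polynomial $b$ do not depend on $\rho$. The generating function
$$wI_1'+\Omega I_2'+\tfrac{\rho}{48}\,b(I')\sin2w$$
defines a symplectic map which is $O(\rho)$-close to the identity, with $I_1=I_1'+\frac\rho{24}b(I')\cos2w$ and $I_2=I_2'$. It cancels the term $b\cos2w$ against the first term, and changes everything else by $O(\rho)$.

For small $\rho$, Theorem \ref{thm:KAM} now gives a twist torus of $F_{Q_0}$ with $e$ and $\iota$ small. By Lemma \ref{lem:open}(a), the same holds for all $Q$ near $Q_0$, and hence for their non-zero multiples.
\end{proof}

\subsection{Orbits around an attracting charge}

\begin{proposition}\label{prop:charge}
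Suppose that $m_1\leq1$ and that the tide $Q$ lies in $\cC$. For every sufficiently small $R$, the Hamiltonian $H^{tc}$ has a twist torus over $U_R$.
\end{proposition}

\begin{proof}
Let $\lambda=(2-m_1)/2>0$ and $\mu=R^3$. Substitute $x=Rx'$ and $y=\sqrt{\lambda/R}\,y'$. By \eqref{eq:tide}, up to an additive constant and a constant factor, $H^{tc}$ becomes
$$-\frac1{2L^2}+\mu\big(\lambda^{-1}Q(x')+R^2W_R(x')\big),$$
with $W_R$ bounded in every $C^k$ on $\{|x'|\leq2\}$. We work on a compact neighbourhood of the product of the torus given by Proposition \ref{prop:secular} for $Q/\lambda$ with the circle $\{L=1\}$.

There is only one fast angle, and its frequency $L^{-3}$ does not vanish. Averaging over it therefore involves no small divisors and can be repeated any number of times \cite{AKN}. For each $M$ we obtain a symplectic change of variables, $O(\mu)$-close to the identity, after which the Hamiltonian is
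$$-\frac1{2L^2}+\mu\big(\lambda^{-1}\overline Q+R^2Z_R\big)+O(\mu^M).$$
Here $\overline Q$ is the mean of $Q$ over $l$, the function $Z_R$ is bounded and independent of $l$, and the estimates hold in every $C^k$. Fix $M>1+r(3)/2$.

Now put $L=1+\sqrt\mu\,Y$ and $\vartheta=\sqrt\mu\,l\in\R/2\pi\sqrt\mu\,\Z$, so that $dL\wedge dl=dY\wedge d\vartheta$. After adding $\frac12$ and dividing by $\mu$, the Hamiltonian is
$$\mu^{-1/2}Y-\tfrac32Y^2+F_{Q/\lambda}+f_R .$$
Only the last remainder above depends on $\vartheta$, and each $\vartheta$-derivative costs a factor $\mu^{-1/2}$. Thus
$$\|f_R\|_{C^{r(3)}}=O\big(\mu^{1/2}+R^2+\mu^{M-1-r(3)/2}\big)\longrightarrow0 .$$
Lemma \ref{lem:fast} gives a twist torus. On it $L$ is close to $1$ and $e,\iota<1/5$, so it lies over $U_R$.
\end{proof}

\section{Invariant tori over $K_\epsilon$}\label{sec:geodesics}

We now pass from the test charge to the geodesic flow of the Ricci-flat metric. The following result plays the role for tori that the deformation argument of \cite[Section 8]{Oli} plays for equilibria.

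\subsection{Transferring tori}

\begin{proposition}\label{prop:transfer}
Let $U\Subset T$ be a $\tau$-invariant open set over which $P$ is trivial, and suppose that $H^{tc}$ has a twist torus over $U$. For all small $\epsilon$, the geodesic Hamiltonian of $X_\epsilon$ has a twist torus over $P|_U/\Z_2$. Its covectors are within $O(\sqrt\epsilon)$ of $\pm\epsilon\theta$.
\end{proposition}

\begin{proof}
We work on the double cover $P|_U$. Write $\theta=d\psi+\cA$ and put $\vartheta=\epsilon\psi\in\R/2\pi\epsilon\Z$. In the coordinates $(x,\vartheta)$, and over compact subsets of $U$, the metric
$$g^{gh}_\epsilon=h_\epsilon^{-1}(d\vartheta+\epsilon\cA)^2+h_\epsilon|dx|^2$$
is $O(\epsilon)$-close to the Euclidean metric in every $C^k$. So (F1) holds with coordinate derivatives. For a covector $\xi=\xi_0\,d\vartheta+\xi'\cdot dx$, the geodesic Hamiltonian of $g_\epsilon^{hk}$ is therefore
$$H=\tfrac12h_\epsilon\xi_0^2+\tfrac12h_\epsilon^{-1}|\xi'-\epsilon\xi_0\cA|^2+O(\epsilon^2),$$
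where the error is estimated in every $C^k$ on bounded sets of covectors.

Substitute $\xi_0=1+\sqrt\epsilon\,Y$ and $\xi'=\sqrt\epsilon\,y$. The symplectic form becomes $\sqrt\epsilon\,(dY\wedge d\vartheta+dy\wedge dx)$, and
$$\epsilon^{-1}\big(H-\tfrac12\big)=\epsilon^{-1/2}Y+\tfrac12Y^2+\tfrac12|y|^2+\tfrac12h(x)+O(\sqrt\epsilon).$$
This holds in every $C^k$, for $|Y|<1$ and $(x,y)$ in a compact neighbourhood of the given torus. Lemma \ref{lem:fast}, with $H_0=H^{tc}$ and $\kappa=1$, gives a twist torus in $T^*(P|_U)$. By Lemma \ref{lem:open}(b) it descends to $T^*X$. The last assertion follows because $y$ and $Y$ stay bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The ring $U_R$ is $\tau$-invariant and homotopy equivalent to a circle, so $P$ is trivial over it. Propositions \ref{prop:charge} and \ref{prop:transfer} give a twist torus in $T^*X\setminus0$ lying over $U_R$. By Lemma \ref{lem:open}(a), the geodesic Hamiltonian of $g_\epsilon^{hk}$, or of any sufficiently close metric, has a KAM family in a small neighbourhood of this torus.

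The tori of this family fill a compact set of positive measure in $T^*X\setminus0$. Each lies in an energy level, and the Hamiltonian is homogeneous. Radial projection therefore takes them to invariant tori in the unit cotangent bundle, which by Fubini's theorem fill a set of positive Liouville measure. This set lies over $U_R$, so its complement has positive measure too, and the flow is not ergodic. Example \ref{ex:main} shows that the hypotheses can be satisfied. \qed

\section{Eigenfunctions on Foscolo's $K3$ surfaces}\label{sec:quantum}

The proof of Theorem \ref{thm:quantum} has two ingredients. In \ref{ss:stretch} we find a volume-preserving Ricci-flat deformation which lengthens all trapped geodesics. In \ref{ss:close} we show that, for almost every metric in a family, the derivative of the Laplacian hardly couples very close eigenvalues. We combine these with Theorem \ref{thm:quasi} in \ref{ss:proofQ}.

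\subsection{Stretching the fibres}\label{ss:stretch}

Orient $X$ so that the $\omega_i^{hk}$ are self-dual.

\begin{lemma}\label{lem:form}
Let $U\Subset T$ and $\delta>0$. For all small $\epsilon$ there is a harmonic anti-self-dual $2$-form $\alpha$ on $X_\epsilon$ such that, over $U$,
$$\big|\alpha-(\epsilon\,\theta\wedge dx_1-dx_2\wedge dx_3)\big|<\delta .$$
\end{lemma}

\begin{proof}
Fix a small $\rho>0$. Near each charge, in coordinates centred there, replace $dx_2\wedge dx_3$ by $d(\zeta\,x_2\,dx_3)$. Here $\zeta$ is a radial cutoff, equal to $0$ on the $\rho$-ball and to $1$ outside the $2\rho$-ball. This gives a closed $\tau$-invariant form $\beta_0$ on $\T_\Lambda$, bounded independently of $\rho$. It pulls back to $X$ and extends by zero over the ALF pieces.

The form $\beta=\omega_1^{hk}-2\beta_0$ is closed and uniformly bounded. Away from the $2\rho$-balls, (F1) shows that it equals $\epsilon\,\theta\wedge dx_1-dx_2\wedge dx_3+o(1)$, and so is anti-self-dual up to $o(1)$. With (F2) this gives
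$$\|\beta^+\|_{L^2}^2\leq\epsilon\,(C\rho^3+o(1)).$$
Write $\beta=\beta_H+d\gamma$ with $\beta_H$ harmonic, and let $\alpha=\beta_H^-$. We have $\|d\gamma\|^2=2\|d^+\gamma\|^2$, and the sum $\beta^+=\beta_H^++d^+\gamma$ is orthogonal. Hence
$$\|\beta-\alpha\|_{L^2}^2=\|\beta_H^+\|^2+\|d\gamma\|^2\leq2\|\beta^+\|^2 .$$

Now lift to the local covers with coordinates $(x,\vartheta)\in\R^4$ used in Proposition \ref{prop:transfer}. Consider a ball of fixed radius, depending only on $U$, centred over a point of $U$. It covers its image $O(1/\epsilon)$ times, so on it the squared $L^2$-norm of $\alpha-\beta$ is at most $C\rho^3+o(1)$. On this ball the metric converges smoothly to the flat one, $\beta$ converges smoothly to a constant form, and $\alpha$ is harmonic. Interior elliptic estimates give $|\alpha-\beta|\leq C\rho^{3/2}+o(1)$ over $U$. Choose first $\rho$ and then $\epsilon$ small.
\end{proof}

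Let $I_1$ be the complex structure of $\omega_1^{hk}$. The tensor $k(u,v)=\alpha(u,I_1v)$ is symmetric and trace-free. It is the infinitesimal Einstein deformation obtained by moving the K\"ahler class in the direction $[\alpha]$. On the K3 surface all such deformations are integrable. More precisely, the nearby Ricci-flat metrics of fixed volume form, modulo diffeomorphisms, a real-analytic family $g_z$ with $z$ in a ball of $\R^{57}$, whose tangent space at $z=0$ is the space of infinitesimal deformations \cite[Chapter 12]{Bes}. We choose coordinates so that $\partial_{z_1}g=k$ at $z=0$.

Apply this to Example \ref{ex:main} with $U=U_R$. A unit vector $v$ dual to a point of the twist torus is almost vertical, by Proposition \ref{prop:transfer}. Then $v$ and $I_1v$ are close to $\pm\partial_\vartheta$ and $\pm\partial_{x_1}$, with the same sign, so $k(v,v)>\frac12$ if $\delta$ and $\epsilon$ are small. Using Lemma \ref{lem:open}(a) and continuity, we conclude the following.

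\begin{proposition}\label{prop:family}
There are a real-analytic family $g_z$ of Ricci-flat metrics of fixed volume, parametrizing an open set of the moduli space, and an open conic set $\cN\subset T^*X\setminus0$, such that for every $z$:
\begin{itemize}
\item the geodesic Hamiltonian of $g_z$ has a KAM family in $\cN$;
\item $(\partial_{z_1}g_z)(\xi^\sharp,\xi^\sharp)\geq\frac14|\xi|^2$ for all $\xi\in\cN$.
\end{itemize}
\end{proposition}

\subsection{Close eigenvalues}\label{ss:close}

We let Laplacians act on half-densities, so that they all act on the same Hilbert space.

\begin{lemma}\label{lem:close}
Let $g_t$, $t\in[t_0,t_1]$, be a real-analytic family of metrics on a closed $4$-manifold, with non-negative Laplacians $\Delta_t$. For almost every $t$ there is $C$ such that every orthonormal eigenbasis $\Delta_t\psi_j=E_j\psi_j$ satisfies
\begin{equation}\label{eq:close}
|\langle\dot\Delta_t\psi_j,\psi_k\rangle|^2\leq C(1+E_j)^6|E_j-E_k|\qquad\text{for all }j\neq k .
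\end{equation}
\end{lemma}

\begin{proof}
By \cite[Theorem VII.3.9]{Kat}, the eigenvalues and an orthonormal eigenbasis can be chosen to depend analytically on $t$. We discard the countably many $t$ at which two branches meet without being identical. In an analytic basis,
$$\langle\dot\Delta\psi_j,\psi_j\rangle=\dot E_j,\qquad \langle\dot\Delta\psi_j,\psi_k\rangle=(E_j-E_k)\langle\dot\psi_j,\psi_k\rangle\quad(j\neq k).$$
So at the remaining values of $t$, the compression of $\dot\Delta$ to each eigenspace is scalar. This proves \eqref{eq:close} when $E_j=E_k$.

Now list the eigenvalues in increasing order and put $S_J=E_1+\dots+E_J$. Since $\dot\Delta$ and $\ddot\Delta$ have order two, their diagonal matrix elements are $O(1+E_j)$. By Weyl's law, $1+E_j$ is comparable to $j^{1/2}$, uniformly in $t$. Locally, $S_J$ is the minimum of finitely many analytic functions. It is therefore piecewise analytic, its derivative can only jump downwards, and $|\dot S_J|\leq CJ^{3/2}$.

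Away from the discarded parameters, second order perturbation theory gives
$$\ddot S_J=\sum_{j\leq J}\langle\ddot\Delta\psi_j,\psi_j\rangle-2D_J,\qquad
D_J=\sum_{\substack{j\leq J<k\\E_j<E_k}}\frac{|\langle\dot\Delta\psi_j,\psi_k\rangle|^2}{E_k-E_j},$$
because the terms with both indices at most $J$ cancel in pairs. As the jumps are negative, $\int\ddot S_J\,dt\geq\dot S_J(t_1)-\dot S_J(t_0)$, and hence $\int D_J\,dt\leq CJ^{3/2}$. It follows that $\sum_JJ^{-3}D_J$ is integrable. For almost every $t$ we thus have $D_J\leq C_tJ^3$ for all $J$.

Given $E_j<E_k$, let $J$ be the largest index with $E_J=E_j$. Then $D_J$ does not depend on the choice of eigenbasis, and $J\leq C(1+E_j)^2$. This gives \eqref{eq:close}, and the case $E_j>E_k$ follows by symmetry.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quantum}}\label{ss:proofQ}

Take the family of Proposition \ref{prop:family}, and let a dot denote $\partial_{z_1}$. The validity of \eqref{eq:close} is a Borel condition on $z$, as it can be expressed through the spectral projections. By Lemma \ref{lem:close} and Fubini's theorem it holds for almost every $z$. Fix such a $z$ and any orthonormal eigenbasis.

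The operator $B=-\dot\Delta$ has principal symbol $\dot g(\xi^\sharp,\xi^\sharp)$, which is at least $\frac14|\xi|^2$ on $\cN$. The quasimodes $v_m$ of Theorem \ref{thm:quasi} are microlocalized in $\cN$. By G\aa rding's inequality,
\begin{equation}\label{eq:speed}
\langle Bv_m,v_m\rangle\geq\big(\tfrac14-o(1)\big)\mu_m\qquad\text{as }E\to\infty,
\end{equation}
uniformly in $m$.

Let $W_m=\{j:|E_j-\mu_m|\leq E^{-20}\}$. The spectral theorem shows that $v_m$ differs from its projection onto the span of $\{\psi_j\}_{j\in W_m}$ by $O(E^{-\infty})$ in $H^2$. This span has dimension $O(E^2)$. By \eqref{eq:close}, the off-diagonal entries of $B$ on it are $O(E^{-7})$, so they contribute $O(E^{-5})$ to the left side of \eqref{eq:speed}. For large $E$ we obtain
$$\sum_{j\in W_m}|\langle v_m,\psi_j\rangle|^2\,|\langle B\psi_j,\psi_j\rangle|\geq\tfrac15\mu_m .$$

There are $O(E^2)$ quasimodes, since they are almost orthonormal and almost contained in a spectral subspace of that dimension. Their Gram matrix therefore has norm at most $2$, and $\sum_m|\langle v_m,\psi_j\rangle|^2\leq2$ for each $j$. Summing over the at least $cE^2$ values of $m$, we find
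$$\sum_{E_j\leq2E/c}|\langle B\psi_j,\psi_j\rangle|\geq\tfrac1{10}c^2E^3 .$$
The operator $B_0=B(1+\Delta)^{-1}$ has order zero. Dividing by $1+E_j\leq 3E/c$ and using Weyl's law gives
$$\liminf_{N\to\infty}\frac1N\sum_{j\leq N}|\langle B_0\psi_j,\psi_j\rangle|>0 .$$
On the other hand, the Liouville mean of the symbol of $B_0$ is a multiple of $\int_X\mathrm{tr}_g\,\dot g$. This vanishes because the volume is fixed. Hence the basis is not quantum ergodic. \qed

\begin{remark}
The numbers $\langle B_0\psi_j,\psi_j\rangle$ are bounded. So the proof shows that they stay away from zero along a sequence of eigenfunctions of positive lower density.
\end{remark}

\section{Examples in higher dimensions}\label{sec:examples}

We finish by proving Theorem \ref{thm:higher}. The examples are resolutions of quotients of products, and the point is to keep a product of twist tori away from the singular set.

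\subsection{The general result}

Let $Z$ be a compact Ricci-flat K\"ahler manifold with a holomorphic volume form. Let $\Gamma$ be a finite group of holomorphic isometries preserving this form, and let $Z^\circ$ be the set where $\Gamma$ acts freely. Suppose that $\pi:Y\to Z/\Gamma$ is a crepant K\"ahler resolution which is an isomorphism over $Z^\circ/\Gamma$. We use the following convergence theorem, proved in \cite{RZ} for projective varieties and in \cite[Theorem 1.6]{CT} in the K\"ahler setting.

\begin{theorem}[Ruan--Zhang, Collins--Tosatti]\label{thm:converge}
Let $\omega_Y$ be a K\"ahler form on $Y$. As $t\to0^+$, the Ricci-flat metrics in the classes $\pi^*[\omega_Z]+t[\omega_Y]$ converge to the metric induced from $Z$, smoothly on compact subsets of $Z^\circ/\Gamma$.
\end{theorem}

\begin{proposition}\label{prop:product}
Suppose in addition that $Z$ is a Riemannian product and that $\Gamma$ does not act freely. Assume that the geodesic Hamiltonian of each factor has a twist torus outside the zero section, and that the product of these tori lies over $Z^\circ$. Then $Y$ has a Ricci-flat metric such that its geodesic flow, and that of every nearby metric, is not ergodic.
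\end{proposition}

\begin{proof}
The geodesic Hamiltonian of $Z$ is the sum of those of the factors. Near the product torus it therefore has the form \eqref{eq:normal}, with $A$ block diagonal and invertible. The frequency may be resonant, but Lemma \ref{lem:open}(a) allows this.

By that lemma and Theorem \ref{thm:converge}, for small $t$ the pull-back to $Z^\circ$ of the Ricci-flat metric on $Y$ has a twist torus near the product torus. By Lemma \ref{lem:open}(b) it descends to $T^*Y$. It lies over a compact subset of $Z^\circ/\Gamma$, whose complement in $Y$ is open and non-empty. We conclude as in the proof of Theorem \ref{thm:main}.
\end{proof}

\subsection{Examples}

Let $S$ be the K3 surface $X_\epsilon$ of Example \ref{ex:main}, with the involution $\sigma$ of Lemma \ref{lem:involution} and the complex structure of $\omega_3^{hk}$. Then $\sigma$ is holomorphic and reverses the holomorphic $2$-form, so its fixed set is a non-empty smooth curve. For small $R$, this curve does not meet the part of $S$ over $U_R$.

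\begin{example}[Holonomy $Sp(n)$]
Choose small radii $R_1,\dots,R_n$ with $R_{i+1}<R_i/5$, so that the rings $U_{R_i}$ are disjoint. For small $\epsilon$, Propositions \ref{prop:charge} and \ref{prop:transfer} give a twist torus over each ring.

Let $Z=S^n$, with $\Gamma$ the symmetric group. The product of these tori avoids the diagonals. The Hilbert scheme $Y=S^{[n]}$ is a crepant K\"ahler resolution of $Z/\Gamma$. It is simply connected, and its Ricci-flat K\"ahler metrics have holonomy $Sp(n)$ \cite{Bea}. Proposition \ref{prop:product} applies.
\end{example}

\begin{example}[Holonomy $SU(n)$]
The case $n=2$ is Theorem \ref{thm:main}. For $n\geq3$, let $Z=S^m$ if $n=2m$, and $Z=S^m\times\Sigma$ if $n=2m+1$. Here $\Sigma$ is a flat elliptic curve with the involution $-1$. Let $\Gamma$ consist of the maps which apply the involution in an even number of factors.

The iterated Borcea--Voisin construction of Cynk and Hulek \cite[Section 2]{CH} gives a crepant resolution $Y\to Z/\Gamma$. It is obtained by blow-ups and finite quotients, so it is K\"ahler. The lifts of elements of $\Gamma$ to the universal cover of $Z$ form a group which is generated by elements with fixed points. Hence $Z/\Gamma$ is simply connected \cite{Arm}, and so is $Y$ \cite[Theorem 7.8]{Kol}. The only $\Gamma$-invariant holomorphic forms on $Z$ have degree $0$ or $n$. By the decomposition theorem \cite{Bea}, the Ricci-flat K\"ahler metrics on $Y$ have holonomy $SU(n)$.

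In each K3 factor take the twist torus over $U_R$. In $T^*\Sigma$, any torus of constant Diophantine momentum is a twist torus. Every non-trivial element of $\Gamma$ acts as $\sigma$ on at least one K3 factor, and $\sigma$ has no fixed points over $U_R$. So the product torus lies over $Z^\circ$, and Proposition \ref{prop:product} applies.
\end{example}

These two examples complete the proof of Theorem \ref{thm:higher}.

\begin{thebibliography}{AKN}
\bibitem[Has]{Has} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by the author and L. Hillairet, Ann. of Math. 171 (2010), 605--618.
\end{thebibliography}

\end{document}
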